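\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OP}[1]{\operatorname{#1}}
\newcommand{\BF}[2]{\langle #1,#2\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmn}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Domination of $K3$ Surfaces with Picard Number at Least $18$ by Products of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that every complex projective $K3$ surface of Picard number at least $18$ is dominated by a product of two curves. The same holds in Picard number $17$ if the odd part of the discriminant group is generated by two elements. The curves come from a spin lift of the Seifert form of a rational elliptic surface. This gives the result for a six-dimensional family, and we reach the remaining surfaces by taking quotients by symplectic involutions and Jacobians of genus one fibrations.
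\end{abstract}

\section{Introduction}

A complex algebraic surface $X$ is said to be dominated by a product of curves, or DPC, if there is a dominant rational map $C\times D\dashrightarrow X$ with $C$ and $D$ smooth projective curves. Equivalently, $X$ is swept out by a family of curves dominated by one fixed curve. Serre \cite{serre} found the first surface which is not DPC, and Schoen \cite{schoen} studied a Hodge-theoretic obstruction. For $K3$ surfaces this obstruction vanishes, because of the Kuga--Satake construction \cite{ks}. It is an open problem to decide which $K3$ surfaces are DPC. In this paper, we solve this problem in Picard number $\rho=18$, the largest Picard number for which it was open.

Let us recall what is known. Kummer surfaces are DPC. By Shioda and Inose \cite{si,inose}, a $K3$ surface with $\rho=20$ is dominated by a Kummer surface. Morrison \cite{morrison} showed that a $K3$ surface with $\rho=19$ has a Shioda--Inose structure, and Ma \cite{ma} showed that a $K3$ surface with such a structure is dominated by a Kummer surface. Hence all $K3$ surfaces with $\rho\geq19$ are DPC.

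For $\rho\leq18$, the transcendental lattice need not come from an abelian surface, even rationally. Paranjape \cite{paranjape} proved that double planes branched along six lines are DPC. Ingalls, Logan and Patashnick \cite{ilp} found another four-dimensional family with $\rho=16$, and pointed out that their construction does not cover all $K3$ surfaces with $\rho=17$ or $18$. For instance, if $p$ is a large prime, no member of these two families has transcendental lattice $U[p]^{\oplus2}$. There are also families of product-quotient $K3$ surfaces with non-symplectic automorphisms \cite{gp,moonen}. In the opposite direction, a very general $K3$ surface is expected not to be DPC. We refer to Chen and Gounelas \cite{cg} for a recent account.

We denote by $T(X)$ the transcendental lattice of a $K3$ surface $X$. Our result is stated as follows.

\begin{thmn}
Let $X$ be a complex projective $K3$ surface. Assume one of the following:
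\begin{itemize}
\item[(i)] $\rho(X)\geq18$;
\item[(ii)] $\rho(X)=17$, and the $p$-part of $T(X)^\vee/T(X)$ is generated by two elements for every odd prime $p$.
\end{itemize}
Then $X$ is dominated by a product of two curves.
\end{thmn}

The condition on $T(X)$ in (ii) holds whenever the discriminant is not divisible by the cube of an odd prime. We do not settle the remaining cases with $\rho=17$.

The geometric input is the family
\begin{equation}\label{family}
X_{a,b}:\quad y^2=w(1-w)\bigl(x^3+a(w)x+b(w)\bigr),\qquad \deg a\leq2,\quad \deg b\leq3 .
\end{equation}
Its very general member is birational to a $K3$ surface with $\rho=14$. To show that it is DPC, we apply the spin representation, as Kuga and Satake do, but to vanishing cycles instead of periods. We obtain two local systems with finite monodromy, and their convolution contains the first homology of the elliptic fibers. Since the fibers are elliptic curves, this inclusion gives a rational map, and not only a correspondence. The view of convolution as a tensor product is that of Katz \cite{katz}, and a similar passage from an orthogonal connection to its spinors appears in the work of Golyshev and Manivel \cite{gm}. For this part of the proof we need only classical Picard--Lefschetz theory.

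Section~\ref{SECTfacts} collects the known results that we use. In Section~\ref{SECTspin}, we construct the spin lift and prove that it is positive semi-definite. In Section~\ref{SECTfamily}, we build the curves and show that every $X_{a,b}$ is DPC. In Section~\ref{SECTlattice}, we follow transcendental lattices through quotients by symplectic involutions and finish the proof.

\section{Preliminaries on $K3$ surfaces and vanishing cycles}\label{SECTfacts}

\subsection{Lattices and rational maps}

We write $U$ for the hyperbolic lattice, $D_n$ and $E_8$ for the positive definite root lattices, and $T[\lambda]$ for a lattice $T$ with its form $\BF{~}{~}$ multiplied by $\lambda$. The $K3$ lattice is $\Lambda=U^{\oplus3}\oplus E_8[-1]^{\oplus2}$.

By a \emph{Hodge lattice} we mean an even lattice $T$ of signature $(2,r-2)$, $r\leq5$, with a line $\C\omega\subset T\otimes\C$ such that
\[
\BF{\omega}{\omega}=0,\qquad \BF{\omega}{\bar\omega}>0,\qquad \omega^\perp\cap T=0 .
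\]

\begin{thm}[\cite{nikulin,morrison,mukai}]\label{THMunique}
A Hodge lattice $T$ has a primitive embedding into $\Lambda$, unique up to $\OP{O}(\Lambda)$. There is a projective $K3$ surface $X_T$, unique up to isomorphism, whose transcendental lattice is Hodge isometric to $T$. It has an elliptic fibration with a section.
\end{thm}

\begin{lem}\label{LEMindex}
If $T'\subset T$ has finite index, there is a dominant rational map $X_{T'}\dashrightarrow X_T$.
\end{lem}
\begin{proof}
By induction, we may assume that $T'$ is the kernel of some $\alpha\in\OP{Hom}(T,\Q/\Z)$. This group is the Tate--Shafarevich group of an elliptic fibration with a section on $X_T$. The torsor corresponding to $\alpha$ is a $K3$ surface with transcendental lattice $\OP{Ker}\alpha$ (\cite{mukai}, \cite[Chapters 11 and 16]{huybrechts}). A genus one fibration dominates its Jacobian.
\end{proof}

The involution of $\Lambda$ exchanging the two copies of $E_8[-1]$ has invariant lattice $U^{\oplus3}\oplus E$, where $E\cong E_8[-2]$. Its coinvariant lattice is also isomorphic to $E_8[-2]$.

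\begin{thm}[\cite{morrison}, {\cite[\S1]{vgs}}]\label{THMinvolution}
Let $X$ be a marked $K3$ surface such that this involution fixes the period and a K\"ahler class. Then it is induced by a symplectic involution of $X$. The minimal resolution $X'$ of the quotient is a $K3$ surface, and the orthogonal complement of the exceptional curves in $H^2(X',\Z)$ is Hodge isometric to $(U^{\oplus3}\oplus\frac12E)[2]$.
\end{thm}

\subsection{Seifert forms}\label{SUBseifert}

\begin{defn}
A \emph{Seifert space} is a finite dimensional real vector space $\Phi=\bigoplus_{z\in\C}\Phi_z$ with a bilinear form $L$ satisfying the following conditions:
\begin{itemize}
\item[(i)] the degrees $z$ with $\Phi_z\neq0$ have distinct imaginary parts;
\item[(ii)] $L$ is symmetric and positive definite on each $\Phi_z$;
\item[(iii)] $L(\Phi_z,\Phi_{z'})=0$ if $\OP{Im}z<\OP{Im}z'$.
\end{itemize}
A \emph{summand} is a graded subspace $\Phi'$ with a graded complement $\Phi''$ such that $L(\Phi',\Phi'')=L(\Phi'',\Phi')=0$.
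\end{defn}

Let $x\cdot y$ be the orthogonal sum of the inner products in (ii). Then $L(x,y)=x\cdot Py$ for an operator $P$ such that $P-1$ strictly raises the imaginary part of the degree. We write $P^t$ for its transpose and $P^{-t}$ for the inverse of $P^t$. By (iii), the grading and $L+L^t$ determine $L$.

Let $\Delta\subset\C$ be the closed unit disc. Let $f:Z\to\Delta$ be a proper holomorphic map from a manifold of dimension $n=1$ or $2$, with nondegenerate critical points. Assume that distinct critical values have distinct imaginary parts, and that all of them lie close to $0$. Let $F$ and $F'$ be the preimages of the boundary arcs of length $\pi/2$ centered at $1$ and $-1$. We set
\[
\Phi(f)=H_n(Z,F;\R),\qquad \Phi'(f)=H_n(Z,F';\R).
\]
The thimbles over horizontal rays going to the right form a basis of $\Phi(f)$, graded by the critical values. Those going to the left form a dual basis of $\Phi'(f)$ for the intersection pairing, up to sign. Turning the arc counterclockwise by $\pi$ gives a map $\varrho:\Phi(f)\to\Phi'(f)$. Let $L(x,y)$ be the intersection number of $x$ and $\varrho y$, with the sign for which $L(e,e)=1$ for thimbles $e$. Then $\Phi(f)$ is a Seifert space. The thimbles are orthonormal, and $P$ is the matrix of $\varrho$ when the left thimbles are suitably oriented.

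\begin{thm}[{cf.\ \cite[Part I, \S2]{agv}, \cite{gabrielov}}]\label{THMpl}
Let $\partial:\Phi(f)\to H_{n-1}(F,\R)$ be the boundary map. We have the following, where the signs do not depend on $f$.
\begin{itemize}
\item[(i)] If $n=1$, then $L(x,y)+L(y,x)$ is the standard inner product of the $0$-cycles $\partial x$ and $\partial y$.
\item[(ii)] If $n=2$, then $\{x,y\}:=L(x,y)-L(y,x)$ is the intersection number of $\partial x$ and $\partial y$ up to sign. The monodromy around a critical value $z$, along its horizontal ray, sends $\partial x$ to $\partial(x\pm\sum_e\{x,e\}e)$. Here $e$ runs over an orthonormal basis of $\Phi(f)_z$.
\item[(iii)] (Thom--Sebastiani.) For functions $f,g$ on curves, the products of thimbles are the thimbles of $f(c)+g(d)$, and the Seifert form on them is the tensor product of those of $f$ and $g$.
\end{itemize}
\end{thm}

\section{A spin lift of vanishing cycles}\label{SECTspin}

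In this section, we attach two Seifert spaces $S$ and $S^*$ to a rational elliptic surface with an involution. The goal is Proposition~\ref{PROPspin}.

\subsection{A symmetric rational elliptic surface}\label{SUBres}

Choose $z_1,\dots,z_6\in\C$ with $\sum|z_j|<1/10$, such that the $\OP{Im}z_j$ are linearly independent over $\Q$ and the numbers $w_j=\tanh^2(z_j/2)$ are algebraically independent over $\Q$. We put $z_{-j}=-z_j$.

The map $(a,b)\mapsto4a^3+27b^2$ from $\C^7$ to the space of sextics is dominant. Indeed, its differential $12a^2\,\delta a+54b\,\delta b$ is injective when $b$ has degree $3$ and is prime to $a$. Hence we can fix $a,b$ whose seven coefficients are algebraically independent over $\Q$, and such that $4a^3+27b^2$ has the roots $w_j$. We consider the rational elliptic surface
\begin{equation}\label{defR}
R:\quad y^2=x^3+a(u^2)x+b(u^2),\qquad u=\frac{s-1}{s+1},
\end{equation}
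over the $s$-line. We identify $\Delta$ with its image under $s=e^z$, so that $u=\tanh(z/2)$. The singular fibers of $R$ are twelve nodal curves over the points $z_j$. In particular, the fibers over $s=0,\infty$ are smooth. The involution $\iota:u\mapsto-u$ of $R$ covers $z\mapsto-z$.

Let $(V,L)$ be the Seifert space of $R$ over $\Delta$, with thimbles $e_j$ ($j=\pm1,\dots,\pm6$) and operator $P$. We set
\[
Je_j=e_{-j},\qquad Q(x,y)=x\cdot Jy,\qquad M=P^{-t}P,\qquad N=M-1 .
\]

\begin{lem}\label{LEMV}
For suitable orientations of the $e_j$, we have the following:
\begin{itemize}
\item[(i)] $JPJ=P^{-t}$, that is, $P$ preserves $Q$;
\item[(ii)] $N$ has rank $2$, and $N^2=0$;
\item[(iii)] $L$ induces a definite symmetric form on $K/I$, where $K$ is the kernel and $I$ is the image of $N$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\varrho':V'\to V$ be the second half-turn, where $V'$ is the space of left thimbles. Rotation preserves the intersection pairing, which is symmetric. Hence $\varrho'$ has the matrix $P^{-t}$, and $M$ is the monodromy along $\partial\Delta$.

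The involution $\iota$ sends the right thimble at $z_j$ to the left thimble at $z_{-j}$. So the matrix $A$ of $\iota:V\to V'$ satisfies $Ae_j=\pm e_{-j}$. Since $\iota$ commutes with rotation, we have $A^{-1}P=P^{-t}A$, that is,
\[
(A^{-1}PA)\,A^{-2}=P^{-t}.
\]
Here $A^{-1}PA$ and $P^{-t}$ are unipotent and triangular in the same direction, and $A^{-2}$ is diagonal. Therefore $A^2=1$. After changing the orientations of some thimbles, we have $A=J$. This proves (i).

The vanishing cycles span $H_1(F,\R)$, because $R$ is simply connected. By Theorem~\ref{THMpl}(ii), we get $K=\OP{Ker}(P-P^t)=\OP{Ker}\partial$, which has codimension $2$. The fibration is smooth outside $\Delta$, so the monodromy along $\partial\Delta$ is trivial on $H_1(F,\R)=V/K$. This proves (ii).

Elements of $K$ are represented by closed $2$-cycles disjoint from a fiber, and on them $L$ is the intersection form up to sign. Since $H_2(R,\R)$ has signature $(1,9)$, this form is semi-definite. We have $L(Mx,My)=L(x,y)$, so $L(K,I)=0$. As $L$ is nondegenerate on $V$ and $\dim K+\dim I=\dim V$, the radical of $L|_K$ is exactly $I$.
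\end{proof}

\subsection{Spinors and positivity}

Let $S$ be the exterior algebra on $e_1,\dots,e_6$. We declare its monomial basis $e_A$, $A\subset\{1,\dots,6\}$, to be orthonormal, and give $e_A$ the degree
\[
z_A=\sum_{j\in A}z_j-\frac12\sum_{j=1}^6z_j .
\]
For $j>0$, let $\gamma(e_j)$ be exterior multiplication by $e_j$, and let $\gamma(e_{-j})$ be its transpose. This defines a linear map $\gamma:V\to\OP{End}(S)$ which preserves degrees and satisfies
\[
\gamma(x)\gamma(y)+\gamma(y)\gamma(x)=Q(x,y),\qquad \gamma(x)^t=\gamma(Jx).
\]
Its image generates the algebra $\OP{End}(S)$.

By Lemma~\ref{LEMV}(i), $P$ is an integral point of the maximal unipotent subgroup of the split group $\OP{SO}(Q)$ defined by the ordering of the $\OP{Im}z_j$. Hence it is a product of root elements
\[
x\longmapsto x+m\bigl(Q(e_k,x)e_j-Q(e_j,x)e_k\bigr),
\]
where $m\in\Z$, $k\neq\pm j$ and $\OP{Im}(z_j+z_k)>0$. Let $\tilde P$ be the corresponding product of the operators $1+m\gamma(e_j)\gamma(e_k)$. It is integral and even, and $\tilde P-1$ raises the imaginary part of the degree. We have
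\begin{equation}\label{conj}
\tilde P\gamma(x)\tilde P^{-1}=\gamma(Px),\qquad
\tilde P^{-t}\gamma(x)\tilde P^{t}=\gamma(P^{-t}x).
\end{equation}
The second formula is the transpose of the first, by Lemma~\ref{LEMV}(i).

We make $S$ a Seifert space by $B(x,y)=x\cdot\tilde Py$. We make $S^*$ a Seifert space by using the dual basis, the degrees $-z_A$ and the operator $\tilde P^{-t}$.

\begin{defn}
A Seifert space with operator $P_1$ is \emph{of reflection type} if it satisfies the following conditions:
\begin{itemize}
\item[(i)] its nonzero graded pieces are one-dimensional, and $P_1$ is integral in a homogeneous orthonormal basis;
\item[(ii)] $P_1+P_1^t$ is positive semi-definite;
\item[(iii)] $(1+P_1^{-t}P_1)^2=0$.
\end{itemize}
\end{defn}

\begin{prop}\label{PROPspin}
The Seifert spaces $S$ and $S^*$ are of reflection type, and $V$ is isomorphic to a summand of $S\otimes S^*$.
\end{prop}
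\begin{proof}
Since $M=1+N$ preserves $Q$ and $N^2=0$, the operator $N$ is skew for $Q$. Hence $K=I^\perp$, the plane $I$ is isotropic, and $N=Q(q,\cdot)p-Q(p,\cdot)q$ for a basis $p,q$ of $I$. We put $\tilde N=\gamma(p)\gamma(q)$. Then $\tilde N\neq0$ and $\tilde N^2=0$. Conjugation by $1+\tilde N$ and conjugation by $\tilde P^{-t}\tilde P$ both induce $M$ on $\gamma(V)$. Both operators have determinant $1$, so
\begin{equation}\label{sign}
\tilde P^{-t}\tilde P=c\,(1+\tilde N),\qquad c=\pm1 .
\end{equation}
It follows that
\begin{equation}\label{beta}
\beta(x,y):=B(x,\tilde Ny)=B(x,y)-c\,B(y,x).
\end{equation}
We shall show that $c=-1$ and that $\beta$ is positive semi-definite.

We put $\theta=P^{-1}J\in\OP{O}(Q)$. By (\ref{conj}) and Lemma~\ref{LEMV}(i), we have
\begin{equation}\label{theta}
B(\gamma(v)x,y)=B(x,\gamma(\theta v)y),\qquad \theta^2=M^{-1},\qquad Q(v,\theta v')=L(v',v).
\end{equation}
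In particular, $\theta$ preserves $K$ and $I$, and is an involution on $K$. For $v\in I$, we have $\gamma(v)\tilde N=\tilde N\gamma(v)=0$. Therefore $\beta$ descends to $\bar S=S/\gamma(I)S$. This space has dimension $16$, and it is the spin module of the nondegenerate $8$-dimensional quadratic space $K/I$. Its even and odd parts $\bar S^\pm$ are the half-spin modules, and they are orthogonal to each other for $\beta$.

By Lemma~\ref{LEMV}(iii) and (\ref{theta}), $K/I$ has a basis $v_1,\dots,v_8$ of eigenvectors of $\theta$ with $Q(v_k,\theta v_l)=2\kappa\delta_{kl}$, where the sign $\kappa$ does not depend on $k$. The operators $\gamma_k=\gamma(v_k)$ on $\bar S$ anticommute and have squares $\pm1$. Moreover, $\gamma(\theta v_k)\gamma_k=\kappa$. Since $\gamma(K)$ commutes with $\tilde N$, formula (\ref{theta}) gives
\[
\beta(\gamma_kx,\gamma_ky)=\kappa\,\beta(x,y).
\]
So $\beta$ is invariant under the finite group generated by the products $\gamma_k\gamma_l$. This group spans the even Clifford algebra, and hence acts absolutely irreducibly on each of $\bar S^\pm$. Consequently, the restriction of $\beta$ to each of $\bar S^\pm$ is a real multiple of a positive definite symmetric form.

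Thus $\beta$ is symmetric. It is nonzero, so (\ref{beta}) forces $c=-1$. Now $\beta=B+B^t$, and $\beta(e_A,e_A)=2$ for all $A$, of either parity. Hence both multiples are positive. Together with (\ref{sign}), this shows that $S$ is of reflection type. The same follows for $S^*$, because
\[
\tilde P^{-t}+\tilde P^{-1}=\tilde P^{-1}(\tilde P+\tilde P^t)\tilde P^{-t}
\]
and $\tilde P\tilde P^{-t}$ is conjugate to $\tilde P^{-t}\tilde P$.

Finally, $S\otimes S^*=\OP{End}(S)$ has the inner product $\OP{tr}(\varphi^t\psi)$ and the operator $\psi\mapsto\tilde P\psi\tilde P^{-1}$. By (\ref{conj}), the graded subspace $\gamma(V)$ is stable under this operator and its transpose. So it is a summand. Its Seifert form is
\[
\OP{tr}\bigl(\gamma(Jx)\gamma(Py)\bigr)=32\,Q(Jx,Py)=32\,L(x,y),
\]
and $\gamma/\sqrt{32}$ is the required isomorphism.
\end{proof}

\section{Domination of the family (\ref{family})}\label{SECTfamily}

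In this section, we realize $S$ and $S^*$ by curves and map their product onto $R$. We then pass to all members of the family by specialization.

\subsection{Construction of the curves}

\begin{lem}\label{LEMcurve}
Let $\Phi$ be $S$ or $S^*$. There is a connected Galois covering $\sigma:C\to\P^1$, with ramification indices at most $2$ and branched exactly over the points $e^z$ with $\Phi_z\neq0$, such that $\Phi$ is a summand of the Seifert space of $\log\sigma$ over $\Delta$.
\end{lem}
\begin{proof}
Let $P_1$ be the operator of $\Phi$, and let $\bar\Phi$ be the quotient of $\Phi$ by the radical of $P_1+P_1^t$. The basis vectors map to vectors $r_z$ of norm $2$, which generate a positive definite integral lattice. So the reflections $g_z$ in the $r_z$ generate a finite group $W$.

By Coxeter's identity, the product of these reflections, ordered by $\OP{Im}z$, is induced by $-P_1^{-t}P_1$ or its inverse. The radical is the kernel of $1+P_1^{-t}P_1$, and this operator has square zero. Hence the product is trivial on $\bar\Phi$. By the Riemann existence theorem, there is a connected $W$-covering $\sigma$ with monodromy $g_z$ along the horizontal ray to $z$, and with no other branch points.

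We have $H_0(F,\R)=\R[W]$, and $\partial$ identifies $\Phi(\log\sigma)_z$ with the $(-1)$-eigenspace of $g_z$. The reflection representation $\bar\Phi$ is a sum of pairwise non-isomorphic irreducible representations. So it has an equivariant isometric embedding into $\R[W]$. The decomposition $\R[W]=\bar\Phi\oplus\bar\Phi^\perp$ splits every eigenspace, and hence gives a graded decomposition of $\Phi(\log\sigma)$. By Theorem~\ref{THMpl}(i), it is orthogonal for the symmetrized Seifert form. The first part has a basis mapping to the $r_z$, with Gram matrix $P_1+P_1^t$. Since a Seifert form is determined by its symmetrization, this part is a summand isomorphic to $\Phi$.
\end{proof}

Let $\sigma:C\to\P^1$ and $\sigma':D\to\P^1$ be the coverings obtained from $S$ and $S^*$.

\begin{prop}\label{PROPR}
There is a dominant rational map $C\times D\dashrightarrow R$ under which $s$ pulls back to $\sigma(c)\sigma'(d)$.
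\end{prop}
\begin{proof}
Let $Y\to\P^1$ be the pencil $s=\sigma(c)\sigma'(d)$, with its base points blown up. The coverings are unramified over $0$ and $\infty$, so the base points give sections. In particular, the generic fiber is geometrically connected.

The critical points over $\C^\times$ are the pairs of ramification points. They are nondegenerate and lie over $\Delta$, and $\log s=\log\sigma+\log\sigma'$ along their thimbles. By Theorem~\ref{THMpl}(iii), Lemma~\ref{LEMcurve} and Proposition~\ref{PROPspin}, $V$ is a summand of the Seifert space of $Y$ over $\Delta$.

Let $\Omega\subset\C^\times$ be the complement of the critical values of $Y$, and put $G=\pi_1(\Omega\cap\Delta)$. We apply Theorem~\ref{THMpl}(ii) to both $Y$ and $R$. It shows that $H=\partial V\subset H_1(Y_s,\R)$ is stable under $G$, and that
\begin{equation}\label{subquot}
H/\OP{rad}H\;\cong\;V/\OP{rad}\{~,~\}\;\cong\;H_1(R_s,\R)
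\end{equation}
as $G$-modules, where $\OP{rad}H$ is the radical of the intersection form on $H$.

The group $\pi_1(\Omega)$ is generated by $G$ and a loop around $0$. We shall show that (\ref{subquot}) is also compatible with this loop. We move the base point to $s=-1$. For negative real $s$, the curve $Y_s$ is a covering of the $\sigma$-line, branched inside the two disjoint discs $e^\Delta$ and $se^\Delta$. It is trivial over the annulus between them. When $s$ tends to $0$ or to $\infty$ along the negative axis, $Y_s$ degenerates to a nodal curve in the smooth surface $Y$. In both cases, the vanishing cycles are all the lifts of the core circle of the annulus. Hence the monodromies around $0$ and $\infty$ are the same unipotent operator $\tau$, and $\tau^{-2}$ is the monodromy along $\partial\Delta$.

Therefore $\tau^2$ preserves $H$ and acts trivially on (\ref{subquot}). The same holds for $\tau=\exp(\frac12\log\tau^2)$. The monodromy of $R$ around $0$ is trivial as well. Thus the local system $\mathcal V=H_1(R_s,\Q)$ on $\Omega$ becomes a subquotient of $\mathcal H=H_1(Y_s,\Q)$ over $\R$.

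By Deligne's semisimplicity theorem \cite[4.2.6]{deligne}, the space $A=\OP{Hom}(\mathcal V,\mathcal H)$ is nonzero. By the theorem of the fixed part \cite[4.1.2]{deligne}, it is a Hodge structure of weight $0$, and $A\otimes\mathcal V\to\mathcal H$ is a morphism of variations of Hodge structure. The monodromy of $\mathcal V$ contains transvections in two independent vectors. So $\mathcal V$ is absolutely irreducible, and this morphism is injective. Since $\mathcal V$ and $\mathcal H$ have exactly the Hodge types $(-1,0)$ and $(0,-1)$, the space $A$ is of type $(0,0)$.

A nonzero element of $A$ therefore comes from a homomorphism of abelian schemes \cite[4.4.3]{deligne}. Its dual is a surjection from the Jacobian of the generic fiber of $Y$ onto the generic fiber of $R$. We compose it with the Abel--Jacobi map defined by a section of $Y$.
\end{proof}

\subsection{Specialization}

\begin{thm}\label{THMfamily}
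For all polynomials $a,b$ with $\deg a\leq2$ and $\deg b\leq3$, the surface $X_{a,b}$ is DPC.
\end{thm}
\begin{proof}
First, let $a,b$ be as in Subsection~\ref{SUBres}. For $w=u^2$, we have
\[
w(1-w)=s\left(\frac{2u}{s+1}\right)^2 .
\]
Hence $\C(X_{a,b})\subset\C(R)(\sqrt s)$. By Proposition~\ref{PROPR}, the latter field embeds into the function field of the product of the curves with function fields $\C(C)(\sqrt\sigma)$ and $\C(D)(\sqrt{\sigma'})$. So $X_{a,b}$ is DPC.

Next, let $(a_0,b_0)$ be arbitrary. Choose $(a_1,b_1)$ with coefficients algebraically independent over the field generated by those of $(a_0,b_0)$. Let $X_t$ be the surface over $\C(t)$ with parameters $(a_0+ta_1,b_0+tb_1)$. These coefficients are algebraically independent over $\Q$. So there is a field isomorphism $\overline{\C(t)}\cong\C$ taking them to those of $(a,b)$. It follows that there is a dominant map $C_1\times C_2\dashrightarrow X_t$ over a finite extension $k$ of $\C(t)$.

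Let $O\subset k$ be a discrete valuation ring over $t=0$. After enlarging $k$, we may assume that $C_1$ and $C_2$ have regular semistable models over $O$. Blowing up the singular points of their product, we obtain a regular proper model $\mathcal Z$. Every component of its special fiber is birational to a product of curves, since the exceptional divisors are quadrics.

The surface $X_{a_0,b_0}$ is integral, so it defines a discrete valuation of $k(X_t)$ with residue field $\C(X_{a_0,b_0})$. We extend it to $k(C_1\times C_2)$. The new residue field is a finite extension of $\C(X_{a_0,b_0})$. If the center of the valuation on $\mathcal Z$ is a divisor, this is the function field of a component of the special fiber. Otherwise it is the function field of a ruled surface, by Abhyankar's theorem \cite[Proposition 3]{abhyankar}. In both cases, $X_{a_0,b_0}$ is DPC.
\end{proof}

We set $T_0=U[2]^{\oplus2}\oplus D_4[-1]$. This is a $2$-elementary lattice of signature $(2,6)$ and discriminant $64$, and it is unique in its genus \cite[3.6.2]{nikulin}.

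\begin{cor}\label{CORT0}
If a Hodge lattice $T$ has a primitive embedding into $T_0$, then $X_T$ is DPC.
\end{cor}
\begin{proof}
The lattices $T_0$ and $S_0=U\oplus D_4[-1]^{\oplus3}$ have opposite discriminant forms, so they are orthogonal complements of each other in $\Lambda$. By Theorem~\ref{THMunique}, the N\'eron--Severi lattice of $X_T$ contains $S_0$ primitively. Up to reflections and sign, $U$ defines an elliptic fibration with a section, and each copy of $D_4[-1]$ lies in the root lattice of a fiber.

Two orthogonal copies of $D_4$ never span a primitive sublattice of an irreducible root lattice: they have finite index in a copy of $D_8$ or in $E_8$. So there are three distinct fibers of type $D$ or $E$. We put them over $w=0,1,\infty$. At these points, the Weierstrass coefficients of degrees $8$ and $12$ vanish to orders at least $2$ and $3$. Hence they are $w^2(1-w)^2a(w)$ and $w^3(1-w)^3b(w)$, with $\deg a\leq2$ and $\deg b\leq3$. Thus $X_T$ is birational to $X_{a,b}$.
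\end{proof}

\section{Symplectic involutions and transcendental lattices}\label{SECTlattice}

At odd primes, $T_0$ is large enough to contain the lattices in the main theorem primitively. At the prime $2$ it is not. In this section, we remove this restriction by taking quotients by symplectic involutions.

\subsection{Raising the divisibility by $2$}

Let $T$ be an even lattice and $\Pi\subset T/2T$ a subspace, with preimage $T_\Pi\subset T$. We say that $\Pi$ is \emph{null} if $\BF{v}{T}\subset2\Z$ and $\BF vv\in4\Z$ for all $v\in T_\Pi$. For a Hodge lattice of rank $r$, we put $m=\max(r-3,0)$, so that $m\leq2$.

\begin{lem}\label{LEMstep}
Let $T$ be a Hodge lattice and $\Pi\subset T/2T$ a null subspace of dimension $m$. Put $T'=(\frac12T_\Pi)[2]$. Then there is a rational map $X_T\dashrightarrow X_{T'}$ of degree $2$.
\end{lem}
\begin{proof}
Take lifts of a basis of $\Pi$, and add to them large even multiples of vectors spanning a negative definite space of dimension $m$. After saturation, we get a primitive negative definite sublattice $T_1\subset T$ of rank $m$ with image $\Pi$. Let $t_1,\dots,t_{r-m}$ be a basis of a complement of $T_1$ as a group. Note that $r-m\leq3$.

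The lattice $T_1[-\frac12]$ is even and positive definite of rank at most $2$. So it embeds primitively into $E_8$ \cite[1.12.4]{nikulin}. This gives a primitive embedding $\varepsilon:T_1\to E$. Let $\xi_i,\eta_i$ be standard bases of the three copies of $U$. We define
\[
t_i\longmapsto\xi_i+\tfrac12\BF{t_i}{t_i}\eta_i+\sum_{j<i}\BF{t_i}{t_j}\eta_j,\qquad
v\longmapsto\varepsilon(v)+\sum_i\BF{v}{t_i}\eta_i\quad(v\in T_1).
\]
This is a primitive embedding of $T$ into $U^{\oplus3}\oplus E\subset\Lambda$. Since the numbers $\BF{v}{t_i}$ are even, we have
\[
(T\otimes\Q)\cap(U^{\oplus3}\oplus\tfrac12E)=T+\tfrac12T_1=\tfrac12T_\Pi .
\]

The complement of $T$ in $U^{\oplus3}\oplus E$ is hyperbolic. A general positive vector in it is orthogonal to no $(-2)$-vector of $T^\perp\subset\Lambda$, because the coinvariant lattice $E_8[-2]$ has no such vector. By the surjectivity of the period map, it is a K\"ahler class for a marking of $X_T$ extending our embedding. The assertion follows from Theorems~\ref{THMinvolution} and~\ref{THMunique}.
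\end{proof}

\begin{prop}\label{PROPladder}
Let $T$ be a Hodge lattice with a primitive embedding into $T_0$. Then $X_{2^kT}$ is DPC for arbitrarily large $k$.
\end{prop}
\begin{proof}
The image of $2T_0^\vee$ in $T_0/2T_0$ is a null subspace of codimension $2$. Since $T/2T$ injects into $T_0/2T_0$, it has a null subspace of dimension $m$. Choose a basis $b_1,\dots,b_r$ of $T$ whose first $m$ vectors span this subspace. Lemma~\ref{LEMstep} replaces $T$ by the lattice with the ordered basis
\[
b_{m+1},\ \dots,\ b_r,\ \tfrac12b_1,\ \dots,\ \tfrac12b_m
\]
and the doubled form. In the new lattice, the first $r-m$ basis vectors span a null subspace. Since $r-m\geq m$, we can repeat the operation indefinitely.

After $2r$ steps, the basis is back in its original order. Every basis vector has been halved $2m$ times, and the form has been multiplied by $4^r$. The resulting Hodge lattice is isometric to $2^{r-2m}T$, and $r-2m\geq1$ because $r\leq5$. All the surfaces obtained in this way are dominated by $X_T$, which is DPC by Corollary~\ref{CORT0}.
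\end{proof}

\subsection{Proof of the main theorem}

Let $X$ be as in the theorem, and put $T=T(X)$. It is a Hodge lattice of rank $r=22-\rho(X)$.

Let $p$ be an odd prime. We have $T_0\otimes\Z_p\cong U^{\oplus4}\otimes\Z_p$, and we claim that $T\otimes\Z_p$ embeds primitively into it. Any $\Z_p$-lattice of rank $n$ embeds primitively into $U^{\oplus n}\otimes\Z_p$, by the formula used for the $t_i$ above. This settles the case $r\leq4$. If $r=5$, the assumption shows that $T\otimes\Z_p$ is the orthogonal sum of a unimodular lattice of rank $3$ and a lattice of rank $2$. Each of them embeds primitively into $U^{\oplus2}\otimes\Z_p$, and the claim follows.

The space $T\otimes\Q_2$ embeds into $T_0\otimes\Q_2$, because the difference of the dimensions is at least $3$ \cite[63:21]{omeara}. The space $T\otimes\R$ embeds into $T_0\otimes\R$, by the signatures. By the Hasse--Minkowski theorem, we may regard $T\otimes\Q$ as a subspace of $T_0\otimes\Q$.

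For almost all $p$, the lattice $T\otimes\Z_p$ is unimodular and contained in $T_0\otimes\Z_p$, hence primitive there. For each of the remaining odd $p$, the claim and Witt's theorem give an isometry $g_p$ of $T_0\otimes\Q_p$ such that $T\otimes\Z_p$ is primitive in $g_p(T_0\otimes\Z_p)$. Let $T_0'$ be the lattice obtained from $T_0$ by these local changes. It lies in the genus of $T_0$, so $T_0'\cong T_0$.

The Hodge lattice $T^\flat=(T\otimes\Q)\cap T_0'$ is primitive in $T_0'$, and it agrees with $T$ at every odd prime. So $2^kT^\flat\subset T$ for all large $k$. By Proposition~\ref{PROPladder}, we can choose such a $k$ for which $X_{2^kT^\flat}$ is DPC. By Lemma~\ref{LEMindex}, this surface dominates $X_T\cong X$. Hence $X$ is DPC.\qed

\end{document}
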